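\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}

\begin{document}

\title[Cliques have the coarsest thresholds]{The sharp Friedgut--Kalai bound via Bellman functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in the lower bound, conjectured by Friedgut and Kalai, for the total influence of monotone graph properties. A monotone property of probability $1/2$ in $G(n,1/2)$ has total influence at least $(2\ln 2-o(1))\log_2^2 n$, and the property of containing a clique attains this constant. The result extends to uniform hypergraphs and to every fixed edge density.
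\end{abstract}
\maketitle

\section{Introduction}
\subsection{The history of the problem}
Fix $r\ge2$. Let $\mathcal E$ be the set of $r$-element subsets of $\{1,\dots,n\}$, which we call edges. A \emph{monotone property} of $r$-uniform hypergraphs is an increasing function $f:\{0,1\}^{\mathcal E}\to\{0,1\}$ that is invariant under permutations of the vertices. Under the measure $\mu_p$ the edges are present independently with probability $p$. Put $\partial_ef(x)=f(x^{e\to1})-f(x^{e\to0})$. By the Margulis--Russo formula, the total influence
\begin{align}\label{russo}
I_p(f)=\sum_{e\in\mathcal E}\E\,\partial_ef=\frac{d}{dp}\mu_p(f)
\end{align}
measures how sharp the threshold of $f$ is.

Building on the theorem of Kahn, Kalai and Linial \cite{KKL}, Friedgut and Kalai \cite{FK} showed that $I_p(f)\ge c\Var(f)\ln n$. Guided by the property of containing a clique, they conjectured that the right order is $\ln^2n$ for graphs and $(\ln n)^{r/(r-1)}$ for hypergraphs. Bourgain and Kalai \cite{BK} obtained every smaller exponent. For graphs at $p=1/2$, Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS} reduced the loss to $(\ln\ln n)^2$. The recent preprint \cite{OA} proves
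\begin{align}\label{order}
\Var(f)\le C_r\,\frac{I_p(f)}{(\ln n)^{r/(r-1)}}
\end{align}
for $r\ge3$ and all $p$, without monotonicity. We regard this order of magnitude as known for graphs as well.

These results do not say whether cliques are actually extremal. To our knowledge, the best constant in (\ref{order}) and the exact dependence on $\mu_p(f)$ have not been determined for any $r$. We show that cliques are asymptotically extremal. For instance, every monotone graph property with $\mu_{1/2}(f)=\frac12+o(1)$ satisfies
\begin{align}\label{example}
I_{1/2}(f)\ge(2\ln2-o(1))\log_2^2n,
\end{align}
and $2\ln2$ cannot be replaced by a larger number.

\subsection{Main results}
Define
\begin{align*}
w=w(n,p)=(r!)^{\frac1{r-1}}\left(\frac{\ln n}{\ln(1/p)}\right)^{\frac r{r-1}}.
\end{align*}
Asymptotically, this is the number of edges in the largest clique of the random hypergraph. Define also
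\begin{align*}
V(m)=(1-m)\ln\frac1{1-m}\quad\text{for}\quad 0\le m\le\tfrac12,\qquad V(m)=V(1-m).
\end{align*}

\begin{theorem}\label{main}
Fix $r\ge2$, $p_0\in(0,1/2]$ and $\eps>0$. If $n$ is large enough, then for every $p\in[p_0,1/2]$ and every monotone property $f$,
\begin{align}\label{our}
p\,I_p(f)\ge\big(V(\mu_p(f))-\eps\big)\,w(n,p).
\end{align}
\end{theorem}

For $p>1/2$ one applies the theorem to the dual property $1-f(\mathbf 1-x)$, which replaces $p$ by $1-p$. The case $r=2$, $p=1/2$ gives (\ref{example}). The next statement shows that the bound is sharp.

\begin{proposition}\label{sharp}
Fix $r\ge2$, $p\in(0,1/2]$ and $\alpha\in(0,1/2]$. Along a suitable sequence of $n$ and $v$, the property $f$ of containing a clique on $v$ vertices satisfies $\mu_p(f)\to\alpha$ and $p\,I_p(f)=(V(\alpha)+o(1))\,w(n,p)$.
\end{proposition}

By duality, at $p=1/2$ the function $V$ is optimal on all of $[0,1]$. Let $p_\alpha(f)$ be the density at which $f$ has probability $\alpha$.

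\begin{corollary}\label{window}
Let $0<\alpha<\alpha'<1$, and let $f_n$ be monotone properties with $p_{\alpha'}(f_n)\to p\in(0,1/2]$. Then
\begin{align*}
p_{\alpha'}(f_n)-p_\alpha(f_n)\le(1+o(1))\,\frac{p}{w(n,p)}\int_\alpha^{\alpha'}\frac{dm}{V(m)}.
\end{align*}
If $\alpha'\le1/2$, then cliques give equality along a sequence of $n$.
\end{corollary}

The method has a parallel in the work of Ivanisvili and Volberg \cite{IV} on Beckner's inequality. They estimate a $\Phi$-entropy with a Bellman function for which the local concavity condition degenerates to an equality. The gradient then enters through a function that is quadratic near zero and grows more slowly for large values. Similar features appear twice in our proof. First, $V$ solves the degenerate equation for martingales with rare jumps (Lemma~\ref{bellman}). Second, we follow Beckner's power $y^{1+\lambda}$ along a martingale and keep its non-quadratic dependence on the logarithmic gradient (Lemma~\ref{power}). Hermite functions are not needed here.

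\section{The proof of the theorem}
Throughout, $p\in[p_0,1/2]$, $q=1-p$, $0<\eps<1/100$, and $f$ is not constant. Put
\begin{align*}
L=w\ln(1/p),\qquad v_*=L/\ln n,\qquad\text{so that}\qquad v_*^r/r!=w.
\end{align*}
Since $V<1$, we may assume that $I:=I_p(f)\le w/p\le CL$. The constants $c,C$, and those in $O(\cdot)$, depend only on $r$ and $p_0$. The constants $c_\eps,C_\eps$ may also depend on $\eps$. The symbol $o(1)$ refers to $n\to\infty$ with all other parameters fixed, uniformly in $f$ and $p$. It is enough to prove
\begin{align}\label{goal}
V(\mu_p(f))\le pI/w+C\eps .
\end{align}

We reveal the edges in random order. The symmetry of $f$ shows that, when a fraction $\ln n/L$ of the edges is still hidden, the relevant conditional influences are at most $n^{-1+5\eps}$. We then continue until a fraction $s/L$ is hidden, where $s$ is a large constant. The remaining relevant edges split into blocks, and each block changes the conditional mean of $f$ only through a rare jump. The function $V$ adds up the costs of these jumps.

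\subsection{Properties of the Bellman functions}
The function $V$ has a corner at $1/2$. Let $V_\eps$ be the symmetric $C^1$ function that equals $V$ outside $[\frac12-\eps,\frac12+\eps]$ and is quadratic on this interval. It is concave, $|V_\eps-V|\le\eps$, and $0\le V_\eps(m)\le\min(m,1-m)$.

\begin{lemma}\label{bellman}
If $m,m+a\in[0,1]$, then
\begin{align}\label{local}
V_\eps(m)+aV_\eps'(m)-V_\eps(m+a)\le\min(|a|,C_\eps a^2).
\end{align}
\end{lemma}
\begin{proof}
The second derivative of $V_\eps$ is bounded, which gives the quadratic estimate. The left side is convex in $a$ and vanishes at $a=0$. For the linear estimate it is therefore enough, by symmetry, to take $a=1-m$. So we must show that
\[
J(m):=V_\eps(m)+(1-m)V_\eps'(m)-(1-m)\le0.
\]
We have $J=0$ on $[0,\frac12-\eps]$, and $J'=(1-m)V_\eps''+1$. On the middle interval $V_\eps''\le-0.3/\eps$, so $J'\le0$ there. On $[\frac12+\eps,1]$ we have $J'=2-1/m\ge0$ and $J(1)=0$.
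\end{proof}

Let $\tau_e$ be independent uniform variables on $[0,1]$, independent of $x$. At level $u\in(0,1]$ the edges of $U_u=\{e:\tau_e\le u\}$ are \emph{hidden}. Let $\F_u$ be generated by $U_u$ and by $\tau_e,x_e$ for $e\notin U_u$. We use the time $t=\ln(1/u)$, in which every hidden edge is revealed at rate one.

For a function $G\ge0$ write $G_u=\E[G\mid\F_u]$. Suppose now that $0\le G\le1$. Let $\nu$ be the conditional law of the hidden edges, weighted by $G/G_u$. With $\chi_e=(x_e-p)/\sqrt{pq}$, put
\begin{align*}
\ell=\ln\frac1{G_u},\qquad b_e=\E_\nu\chi_e,\qquad
\kappa(b)=\E(1+b\chi)\ln(1+b\chi),\qquad D=\sum_{e\in U_u}\kappa(b_e).
\end{align*}
Then $cb^2\le\kappa(b)\le b^2$. If $\pi$ is the product of the marginals of $\nu$, the relative entropies satisfy
\begin{align}\label{entropy}
D+\KL(\nu\|\pi)=\KL(\nu\|\mu_p)\le\ell .
\end{align}

\begin{lemma}\label{power}
There is a constant $C_0\ge1$ with the following properties.

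\textup{(a)} Let $0\le G\le1$, and let $\lambda=\lambda(t)\in(0,1]$ be smooth. Under the measure $G\,d\Prob$, the drift of the process $e^{-\lambda\ell}$ is at most
\begin{align}\label{drift}
e^{-\lambda\ell}\big(\lambda(1+C_0\lambda)D-\dot\lambda\,\ell\big).
\end{align}

\textup{(b)} Let $G\ge0$, $0<\lambda\le1$ and $\tilde\lambda=\lambda-u\lambda/(1+C_0\lambda)$. Then
\begin{align}\label{hyper}
\E\,G_u^{1+\lambda}\le\big(\E\,G^{1+\tilde\lambda}\big)^{(1+\lambda)/(1+\tilde\lambda)} .
\end{align}
\end{lemma}
\begin{proof}
Let $y=1+b\chi\in[0,1/p]$ and $\varphi(\lambda)=\E y^{1+\lambda}-1$. Then $\varphi(0)=0$, $\varphi'(0)=\kappa(b)$, and
\[
0\le\varphi''(\lambda)=\E y^{1+\lambda}\ln^2y\le C\,\E(y-1)^2\le C_0\kappa(b)\qquad(0\le\lambda\le1).
\]
Hence $\lambda\kappa\le\varphi(\lambda)\le\lambda(1+C_0\lambda)\kappa$ and $\varphi'(\lambda)\le(1+C_0\lambda)\kappa$.

When $e$ is revealed, $G_u$ is multiplied by $1+b_e\chi_e$. Under $G\,d\Prob$, this factor is also the conditional density of $x_e$. This proves (a).

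For one edge, with $G=y$, the left side of (\ref{hyper}) equals
\[
1+(1-u)\varphi(\lambda)\le1+\varphi(\lambda)-u\lambda\kappa\le1+\varphi(\tilde\lambda),
\]
which is at most the right side. The inequality tensorizes by Minkowski's integral inequality, because $\tilde\lambda\le\lambda$.
\end{proof}

The next lemma says that $\ell$ is unlikely to cross a barrier that falls faster than $D$.

\begin{lemma}\label{barrier}
Let $0\le G\le1$, $0<\lambda\le1/C_0$ and $R>0$. Let $\beta$ be a positive decreasing $C^1$ function on $[0,t_0]$, and put $\Delta=\big((1+C_0\lambda)D+\dot\beta\big)_+$. Then
\begin{align*}
\E\big[G\,\one\{\ell\le\beta\text{ at some }t\le t_0\}\big]\le{}&
\Big(e^{\lambda\beta(0)}(\E G)^\lambda+Ct_0(1+\beta(0))e^{-\lambda R/2}\Big)\E G\\
&+\int_0^{t_0}\E\big[G_u\,\Delta\,\one\{\ell\le\beta+R\}\big]\,dt .
\end{align*}
\end{lemma}
\begin{proof}
Stop $X=e^{-\lambda(\ell-\beta)}$ at the first time when $X\ge1$. By (\ref{drift}) its drift is at most $\lambda X\Delta$. Before the stopping time this is at most $\Delta$. If $\ell>\beta+R$, then $\Delta\le2\ell$ gives $\lambda X\Delta\le C(1+\beta(0))e^{-\lambda R/2}$. Now take expectations.
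\end{proof}

\subsection{Symmetry makes the influences small}
Fix $s\ge1$ and $y_0\in(0,1)$, and put
\begin{align*}
u_0=\frac{\ln n}{L},\qquad t_0=\ln\frac1{u_0},\qquad\rho=\frac sL,\qquad Y_j(u)=\E[\partial_jf\mid\F_u].
\end{align*}
The goal of this subsection is the following statement.

\begin{proposition}\label{rare}
We have
\[
\sum_j\E\big[\partial_jf\cdot\one\{Y_j(\rho)\ge y_0,\ Y_j(u_0)\ge n^{-1+5\eps}\}\big]=o(L).
\]
\end{proposition}

Let $P$ be the operator that resamples each edge with probability $\rho$, and put
\[
a_j=P\partial_jf=\E[Y_j(\rho)\mid x]\in(0,1].
\]
Write $x^e$ for $x$ with the edge $e$ flipped. For $G>0$ put $h_e(G)(x)=\big(1-G(x^e)/G(x)\big)_+$.

\begin{lemma}\label{smooth}
At every point $x$,
\begin{align}\label{three}
\sum_ja_j^2\le CL,\qquad h_e(a_j)\le CL\,\frac{a_e}{a_j},\qquad\sum_eh_e(a_j)^2\le CL\ln\frac1{a_j}.
\end{align}
\end{lemma}
\begin{proof}
Let $y$ be the resampled configuration, and let $\alpha_e=\Prob(y_e\ne x_e)\in[\rho p,\rho]$. The covariance of $f(y)$ and $y_j$ is $\Var(y_j)a_j(x)$, and $\Var(y_j)\ge c/L$. So Bessel's inequality gives the first estimate.

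Flipping one edge of $x$ changes the law of $y$ by a factor of at most $CL$. Since $\partial_ea_j=\partial_ja_e$ for $e\ne j$, we get
\[
|\partial_ea_j(x)|\le\max(a_e(x),a_e(x^j))\le CLa_e(x).
\]
This is the second estimate.

Finally, weight the law of $y$ by $\partial_jf(y)/a_j(x)$, and let $\tilde\alpha_e$ be the new probability that $y_e\ne x_e$. The ratio $a_j(x^e)/a_j(x)$ is an affine function of $\tilde\alpha_e$. It equals $1$ at $\tilde\alpha_e=\alpha_e$, and its slope lies in $[0,1/\alpha_e]$. Thus $h_e(a_j)\le(\alpha_e-\tilde\alpha_e)_+/\alpha_e$. The relative entropy of the $e$-th marginal is at least $(\alpha_e-\tilde\alpha_e)_+^2/(2\alpha_e)$. The sum of these entropies is at most $\ln(1/a_j)$, as in (\ref{entropy}).
\end{proof}

For a set $T$ of $l$ edges put $G^T=\prod_{j\in T}a_j^3$. When $T$ is understood, $h_e,\nu,\ell,b_e,D$ refer to $G^T$. Since $h_e\le3\sum_{j\in T}h_e(a_j)$ and $\sum_e\E a_e=I$, Lemma~\ref{smooth} gives
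\begin{gather}
\sum_{|T|=l}(G^T)^{2/3}\le(CL)^l,\qquad\sum_eh_e^2\le ClL\ln\frac1{G^T},\label{tame}\\
\sum_{|T|=l}\sum_e\E\,G^Th_e\le l(CL)^{l+2}.\nonumber
\end{gather}
We also have
\begin{align}\label{bias}
|b_e|\le C\,\E_\nu h_e,\qquad\kappa(b_e)\le\ln(1/p)\,\E_\nu h_e .
\end{align}
Indeed, with all expectations conditioned on $\F_u$,
\[
\nu(x_e=1)-p=pq\,\E\partial_eG/\E G,\qquad\E Gh_e=p\,\E(\partial_eG)_++q\,\E(\partial_eG)_-.
\]
So the marginal of $\nu$ is a mixture of the marginal of $\mu_p$ and a point mass of weight at most $\E_\nu h_e$. The convexity of relative entropy then gives (\ref{bias}).

Given $\theta>0$, split $D=D^\sharp+D^\flat$, where $D^\sharp$ collects the edges with $|b_e|\ge\theta$. By (\ref{tame}) and (\ref{bias}),
\begin{align}\label{flat}
\sum_{|T|=l}\E\,G^T_uD^\flat\le\theta\,l(CL)^{l+2}.
\end{align}

From now on
\[
A=\lfloor(\ln n)^{1/(10r)}\rfloor,\qquad k=A^{2r}\le(\ln n)^{1/5}.
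\]
The following lemma is the source of the sharp constant. A large value of $D$ requires many biased edges. These edges span many vertices, and by symmetry an event that singles out many vertices is very rare.

\begin{lemma}\label{pin}
There is a constant $C_1$ such that the following holds for every small fixed $\delta>0$ and all large $n$. Let $\theta=n^{-\delta}$, $u\ge Au_0$ and $\frac14A\ln n\le\bar\ell\le uL$, and put
\[
d=(1+C_1\delta)\frac{\bar\ell^{\,2}}{uL}+\frac{\bar\ell}{2\sqrt A}.
\]
Then
\begin{align}\label{pinbound}
\sum_{|T|=k}\E\big[G^T_u\,\one\{\ell\le\bar\ell,\ D^\sharp>d\}\big]\le\frac1n .
\end{align}
\end{lemma}
\begin{proof}
Let $v=\lceil(1+C_2\delta)\bar\ell/(u\ln n)\rceil$. The constant $C_2$ will be chosen first, and $C_1$ after it. We have $A/4\le v\le L$. Since $u\ln n\ge cA$, we also have
\begin{align}\label{cheap}
(v+k)\ln L=o\big(\bar\ell/\sqrt A\big).
\end{align}

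Let $Z$ range over the sequences of at most $v$ edges. Write $W(Z)$ for the union of these edges, and $h_Z=\prod_{e\in Z}h_e$. By (\ref{tame}) and the inequality $G^{1/3}\ln^m(1/G)\le(3m)^m$,
\begin{align}\label{total}
\sum_{T,Z}M_{T,Z}\le L^{O(v+k)},\qquad\text{where}\quad M_{T,Z}=\E\,G^Th_Z^2 .
\end{align}
Call $Z$ \emph{wide} if $|W(Z)|\ge v$. Call $Z$ \emph{dense} if $|W(Z)|<v$ and $W(Z)$ contains at least $(1-2\delta)d/\ln(1/p)$ hidden edges.

Fix $T$ and an outcome of $\F_u$ with $\ell\le\bar\ell$ and $D^\sharp>d$. Put $c_e=\kappa(b_e)/\E_\nu h_e$ if $e$ is hidden and $|b_e|\ge\theta$, and $c_e=0$ otherwise. By (\ref{bias}) the nonzero values satisfy
\[
cn^{-2\delta}\le c_e\le\ln(1/p),\qquad\sum_ec_e^2\le CD\le CL .
\]
The variable $\Xi=\sum_ec_eh_e$ has $\nu$-mean $D^\sharp$. Jensen's inequality gives $\E_\nu\ln(1/G^T)\le\ell$, so $\E_\nu\Xi^2\le L^{O(1)}$ by (\ref{tame}). By the Paley--Zygmund inequality, $\Xi\ge(1-\delta)D^\sharp$ with $\nu$-probability at least $L^{-O(1)}$.

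For such a configuration give the edge $e$ the weight $c_eh_e$. Grow sequences $Z$, starting from the empty one, by appending edges that are not contained in $W(Z)$. Stop when $|W(Z)|\ge v$, or when the available edges have total weight less than $\delta D^\sharp$. Every terminal sequence is wide or dense, since each weight is at most $\ln(1/p)$. At every step the available weight is at least $\delta D^\sharp\ge1$. So the products of the weights along the terminal sequences add up to at least $1$. With $c_Z=\prod_{e\in Z}c_e$ and $y_Z=\E_\nu h_Z$, we obtain
\begin{align}\label{either}
\sum_{Z\text{ dense}}c_Zy_Z+\sum_{Z\text{ wide}}c_Zy_Z\ge L^{-O(1)},\qquad\sum_Zc_Z^2\le L^{O(v)} .
\end{align}
We split (\ref{pinbound}) according to which of the two sums is larger.

\emph{The dense case.} By the Cauchy--Schwarz inequality, $\sum_{Z\text{ dense}}\E_\nu h_Z^2\ge L^{-O(v)}$. The set $U_u$ is independent of $x$. So this case contributes at most
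\[
L^{O(v)}\sum_{T,Z}M_{T,Z}\,\Prob(Z\text{ is dense}).
\]
If $|W(Z)|<v$, then the number of hidden edges in $W(Z)$ is binomial. Its mean, multiplied by $\ln(1/p)$, is at most
\[
uL\,(v/v_*)^r\le(1+2C_2\delta)^r\,\bar\ell^{\,2}/(uL),
\]
where we used $\bar\ell\le uL$. If $C_1$ is large in terms of $C_2$, then $(1-2\delta)d$ exceeds $1+\delta$ times this bound by at least $\bar\ell/(4\sqrt A)$. Chernoff's inequality gives $\Prob(Z\text{ is dense})\le\exp(-c\delta\bar\ell/\sqrt A)$. By (\ref{cheap}) and (\ref{total}), the contribution is at most $1/(2n)$.

\emph{The wide case.} Discard the sequences with $y_Z<L^{-Cv}c_Z$. For large $C$ they carry at most half of the wide sum in (\ref{either}). The remaining ones satisfy
\[
y_Z\ge L^{-O(v)}n^{-2\delta v},\qquad\sum y_Z^2\ge L^{-O(v)}.
\]
We use (\ref{hyper}) with $\lambda=\delta$, and we define $\xi$ by $1+\xi=(1+\lambda)/(1+\tilde\lambda)$. Then $(1-C\delta)u\delta\le\xi\le1$. Put $F^{T,Z}=G^Th_Z^{2/(1+\tilde\lambda)}$. Jensen's inequality gives
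\[
\sum_{Z\text{ wide}}(F^{T,Z}_u)^{1+\delta}\ge(G^T_u)^{1+\delta}\sum_{Z\text{ wide}}y_Z^{2+2\xi}
\ge G^T_u\,e^{-\delta\bar\ell}L^{-O(v)}n^{-4\delta\xi v}.
\]
On the other hand, $\E(F^{T,Z}_u)^{1+\delta}\le M_{T,Z}^{1+\xi}$ by (\ref{hyper}). The number $M_{T,Z}$ is constant on the orbit of $(T,Z)$ under permutations of the vertices. This orbit has at least $\binom n{|W(Z)|}$ elements. So (\ref{total}) gives $M_{T,Z}\le L^{O(v+k)}n^{-v}$ for wide $Z$. Therefore this case contributes at most
\[
L^{O(v+k)}\exp\big(\delta\bar\ell-(1-4\delta)\xi v\ln n\big).
\]
For a large constant $C_2$ the exponential factor is at most $e^{-\delta^2\bar\ell}$. By (\ref{cheap}), the contribution is at most $1/(2n)$.
\end{proof}

We now apply Lemma~\ref{barrier} twice, first to sets of $k$ edges and then to single edges. Both times we take $\lambda=1/A$ and $R=(\ln n)/A$. Note that $\lambda R\ge(\ln n)^{0.9}$ and $t_0=o(\sqrt A)$.

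\begin{lemma}\label{tuples}
For large $n$ and every $u\ge u_0$,
\[
\sum_{|T|=k}\E\big[G^T_u\,\one\{G^T_u\ge n^{-1+2\eps}\}\big]\le e^{-\sqrt{\ln n}} .
\]
\end{lemma}
\begin{proof}
A set of $k$ edges spans at least $A^2$ vertices. By symmetry and (\ref{tame}), we have $\E G^T\le n^{-3A^2/4}$. Define the barrier by
\[
\frac1{\beta_0(t)}=\frac2{A^2\ln n}+\frac1{(1-\eps)uL},\qquad\beta(t)=\beta_0(t)e^{-t/\sqrt A}.
\]
On $[0,t_0]$ it satisfies $(1-2\eps)\ln n\le\beta\le\frac12A^2\ln n$, and
\[
-\dot\beta=\beta\Big(\frac{\beta_0}{(1-\eps)uL}+\frac1{\sqrt A}\Big).
\]
Put $\bar\ell=\beta+R=(1+O(1/A))\beta$.

If $u<Au_0$, then $\beta_0/((1-\eps)uL)\ge1-2/A$. Hence $-\dot\beta\ge(1+C_0\lambda)\bar\ell$. Since $D\le\ell$, we get $\Delta=0$ whenever $\ell\le\bar\ell$.

If $u\ge Au_0$, then Lemma~\ref{pin} applies. We take $\delta$ small and at most $\eps/(2C_1)$, so that $-\dot\beta\ge(1+C_0\lambda)d$. When $\ell\le\bar\ell$, it follows that
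\[
\Delta\le2D^\flat+2L\,\one\{D^\sharp>d\}.
\]
Sum the estimate of Lemma~\ref{barrier} over $T$, and use (\ref{tame}), (\ref{flat}) and (\ref{pinbound}). The result is at most $L^{O(k)}(e^{-\lambda R/2}+n^{-\delta})$, which is less than $e^{-\sqrt{\ln n}}$.
\end{proof}

\begin{lemma}\label{single}
Let $g^j=a_j^3$. For large $n$,
\[
\sum_j\E\big[g^j\,\one\{g^j_{u_0}\ge n^{-1+4\eps}\}\big]\le L^{-4}.
\]
\end{lemma}
\begin{proof}
By symmetry $\E g^j\le n^{-3/2}$. Take $\beta=(1-3\eps)e^{-t/\sqrt A}\ln n$ and $\theta=L^{-10}$. Let $\mathcal B_j$ be the event that $\ell\le\beta+R$ and $D^\sharp>\beta/(2\sqrt A)$. When $\ell\le\beta+R$, we have $\Delta\le2D^\flat+2L\one_{\mathcal B_j}$. By (\ref{flat}), the first term contributes $O(L^{-7})$ at each time. In view of Lemma~\ref{barrier}, it is enough to show that for every $u\ge u_0$,
\begin{align}\label{Bj}
\sum_j\E[g^j_u\one_{\mathcal B_j}]\le L^{-15}.
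\end{align}

On $\mathcal B_j$ the set $\mathcal P=\{e\in U_u:|b_e|\ge\theta\}$ has at most $L^{22}$ elements, and it does not contain $j$. By (\ref{bias}), $\sum_{e\in\mathcal P}\E_\nu h_e\ge k+2$. So, with $\nu$-probability at least $L^{-22}$, at least $k$ edges $e\in\mathcal P$ have $h_e\ge L^{-22}$.

The outcomes with $\nu(a_j<L^{-40})\ge L^{-23}$ contribute to (\ref{Bj}) at most
\[
L^{23}\sum_j\E\,a_j^3\one\{a_j<L^{-40}\}\le CL^{-16}.
\]
For the other outcomes, (\ref{three}) shows that with $\nu$-probability at least $L^{-23}$ there are $k$ edges $e\in\mathcal P$ with $a_e\ge L^{-O(1)}$. By the pigeonhole principle, some $k$-element set $T$ with $j\in T\subset\mathcal P\cup\{j\}$ satisfies
\[
G^T_u\ge L^{-O(k)}g^j_u\ge n^{-1+2\eps}.
\]
Each $T$ arises from at most $k$ edges $j$. By Lemma~\ref{tuples}, these outcomes contribute at most $L^{O(k)}e^{-\sqrt{\ln n}}$. This proves (\ref{Bj}).
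\end{proof}

\begin{proof}[Proof of Proposition~\ref{rare}]
We have $\Prob(Y_j(\rho)\ge y_0\mid x)\le a_j/y_0$. So the configurations with $a_j<1/L$ contribute at most $I/(Ly_0)$. On the other configurations $\partial_jf\le L^3g^j$. Among them, those with $g^j_{u_0}\ge n^{-1+4\eps}$ contribute at most $1/L$, by Lemma~\ref{single}. The rest have $g^j_{u_0}\le n^{-\eps}Y_j(u_0)$, and they contribute at most $L^3n^{-\eps}I$.
\end{proof}

\subsection{Splitting the hidden edges into blocks}
We now apply the notation of the first subsection to $G=\partial_jf$, and write $\ell_j,\nu_j,b_{je},D_j$. These quantities do not depend on $\tau_j$ or $x_j$, and $b_{jj}=0$. For events $\mathcal B_j$ put
\[
Q(\mathcal B_j)=\frac1L\sum_j\E[\partial_jf\cdot\one_{\mathcal B_j}].
\]
The total mass of $Q$ is $I/L\le C$.

Fix $\Lambda\ge2$ and $0<\gamma\le\eps$. Given a level $u_1$, put $N=u_1L$. Call $j$ \emph{regular} if, at level $u_1$,
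\[
(1-6\eps)N\le\ell_j\le\Lambda N\qquad\text{and}\qquad\ell_j-D_j\le\gamma N .
\]

\begin{lemma}\label{regular}
If $\Lambda$ is large in terms of $\eps,s,y_0$, then for every fixed $\gamma$ and all large $n$ there is a level $u_1\le u_0$, with $N\to\infty$, such that
\[
Q\big(Y_j(\rho)\ge y_0,\ j\text{ is not regular}\big)\le\eps/s .
\]
\end{lemma}
\begin{proof}
Use (\ref{drift}) with $\lambda=\zeta/(uL)$, so that $\dot\lambda=\lambda$. The drift is at most $-\lambda e^{-\lambda\ell}(\ell-D)+C_0\lambda$. Let $u''<u'$ and $0<\zeta\le u''L$. Conditioning on $\partial_jf=1$, we get
\begin{align}\label{super}
\E\Big[e^{-\frac{\zeta\ell_j(u'')}{u''L}}+\int\lambda e^{-\lambda\ell_j}(\ell_j-D_j)\,dt\ \Big|\ \F_{u'},\ \partial_jf=1\Big]
\le e^{-\frac{\zeta\ell_j(u')}{u'L}}+\frac{C_0\zeta}{u''L},
\end{align}
where the integral runs from level $u'$ to level $u''$. We use this inequality three times.

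First take $\zeta=1$, $u'=u_0$ and $u''=e^{-M}u_0$, where $M$ is a large constant. By averaging over time we find $u_1\in[e^{-M}u_0,u_0]$ with
\[
Q(\ell_j\le\Lambda N,\ \ell_j-D_j>\gamma N)\le Ce^\Lambda/(\gamma M).
\]

Next take $\zeta=\sqrt{\ln N}$, $u'=u_0$ and $u''=u_1$. Markov's inequality gives
\[
Q\big(\ell_j(u_0)\ge(1-5\eps)\ln n,\ \ell_j(u_1)<(1-6\eps)N\big)=o(1).
\]
By Proposition~\ref{rare}, $Q\big(Y_j(\rho)\ge y_0,\ \ell_j(u_0)<(1-5\eps)\ln n\big)=o(1)$ as well.

Finally take $\zeta=\Lambda^{-1/2}$, $u'=u_1$ and $u''=\rho$. This gives
\[
Q\big(\ell_j(u_1)>\Lambda N,\ Y_j(\rho)\ge y_0\big)\le C\big(e^{-\sqrt\Lambda}+\Lambda^{-1/2}\big)/y_0 .
\]
It remains to choose $\Lambda$, and then $M$.
\end{proof}

For the rest of this subsection $Y_j,\nu_j,b_j=(b_{je})_{e\in U_{u_1}}$ and $D_j$ are taken at level $u_1$. Fix a new threshold $\theta\in(0,1)$. For distinct regular edges $i,j\in U_{u_1}$, we say that $i$ \emph{dominates} $j$ if $Y_i\ge Y_j$ and $|b_{ij}|\ge\theta$. Put
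\[
\phi_{je}=\ln\big(1+(1-\eps)b_{je}\chi_e\big),\qquad H_j=\sum_{e\in U_\rho}\phi_{je}.
\]

\begin{lemma}\label{likely}
Let $s$ be large in terms of $\eps$, and let $n$ be large. Condition on $\F_{u_1}$, on $j\in U_\rho$ and on $\partial_jf=1$, where $j$ is regular. Except with probability
\[
e^{-c_\eps s}+C_\eps s^2\Lambda^{3/2}\theta^{-3}\sqrt\gamma,
\]
we have $H_i\ge(1-11\eps)s$ for $i=j$ and for every $i\in U_\rho$ that dominates $j$.
\end{lemma}
\begin{proof}
Let $X$ be a sum of functions of single hidden edges, and let $\omega$ be the vector of their oscillations. By (\ref{entropy}), $\KL(\nu_j\|\pi)\le\gamma N$. The variational formula for relative entropy and Hoeffding's lemma give
\begin{align}\label{conc}
\E_{\nu_j}|X-\E_{\nu_j}X|\le|\omega|\sqrt{(\gamma N+\ln2)/2}\le|\omega|\sqrt{\gamma N}.
\end{align}

We have $|\phi_{je}|\le C_\eps|b_{je}|$ and $D_j\ge(1-7\eps)N$. By concavity, $\E_{\nu_j}\phi_{je}\ge(1-\eps)\kappa(b_{je})$. So (\ref{conc}) shows that $\sum_e\phi_{je}\ge(1-2\eps)D_j$, except with probability $C_\eps\sqrt\gamma$.

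The set $U_\rho$ is a sample of $U_{u_1}$ of density $s/N$, independent of $x$. Given such an $x$, the sum $H_j$ has mean at least $(1-2\eps)sD_j/N$ and variance at most $C_\eps sD_j/N$. By Bernstein's inequality, $H_j\ge(1-10\eps)s$ except with probability $e^{-c_\eps s}$.

Now let $i$ dominate $j$. We have
\[
Y_ib_{ij}=\sqrt{pq}\;\E[\partial_i\partial_jf\mid\F_{u_1}]=Y_jb_{ji}.
\]
Hence $|b_{ji}|\ge\theta$, and $j$ is dominated by at most $C\Lambda N/\theta^2$ edges.

If $\partial_i\partial_jf\ne0$, then $f$ is the AND or the OR of $x_i,x_j$ on the corresponding square. At one corner of this square both edges are pivotal. So the event $\{\partial_if=\partial_jf=1\}$ has probability at least $c\theta$ under both $\nu_i$ and $\nu_j$. Apply (\ref{conc}) for both measures to $X=\sum_e(b_{ie}-b_{je})\chi_e$, and restrict to this event. The two means of $X$ differ by $|b_i-b_j|^2$, so
\[
|b_i-b_j|\le C\sqrt{\gamma N}/\theta .
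\]

For $|b'|\le(1-\eps)\max(|b_{ie}|,|b_{je}|)$ between $(1-\eps)b_{ie}$ and $(1-\eps)b_{je}$, the derivative of $\E_{\nu_j}\ln(1+b'\chi_e)$ in $b'$ is at most $|b_{je}-b'|/\eps$ in absolute value. Therefore
\[
|\E_{\nu_j}(\phi_{ie}-\phi_{je})|\le C_\eps|b_{ie}-b_{je}|\,(|b_{ie}|+|b_{je}|).
\]
Also $|\phi_{ie}-\phi_{je}|\le C_\eps|b_{ie}-b_{je}|$. Together with (\ref{conc}) and the variance of the sampling, these bounds give
\[
\E\Big|\sum_{e\in U_\rho\setminus\{i,j\}}(\phi_{ie}-\phi_{je})\Big|\le C_\eps s\sqrt{\gamma\Lambda}/\theta .
\]
The terms $e=i,j$ are bounded by $C_\eps$. Markov's inequality bounds the probability that $H_i<H_j-1-C_\eps$. The expected number of dominating edges in $U_\rho$ is at most $C\Lambda s/\theta^2$, and a union bound completes the proof.
\end{proof}

Now condition on $\F_\rho$. Let $\mathcal H$ be the set of regular $j\in U_\rho$ with $Y_j(\rho)\ge y_0$. By Bessel's inequality, $|\mathcal H|\le C/y_0^2$.

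We partition $\mathcal H$ as follows. Among the unassigned edges choose $i$ with the largest $Y_i$. Form a block with \emph{center} $i$, consisting of $i$ and all unassigned $j$ with $|b_{ij}|\ge\theta$. Repeat until $\mathcal H$ is exhausted. The center of a block dominates its other members.

We reveal the blocks \emph{in the reverse order of their creation}. So if $B$ has center $i$, then all edges $e$ revealed before $B$ have $|b_{ie}|<\theta$. We choose $\theta$ so small, in terms of $\eps$ and $y_0$, that these edges contribute at most $1$ to $H_i$ in absolute value.

Let $y$ denote the variables of $B$. Let $z$ denote the variables of $U_\rho$ that are still hidden after $B$ is revealed. Put
\[
\Pi'(y)=\exp\sum_{e\in B}\phi_{ie},\qquad\Pi''(z)=\exp\sum_{e\text{ in }z}\phi_{ie}.
\]
Under $\mu_p$, both are products of independent positive factors of mean one. Call a pair $(j,x)$ with $j\in B$ and $\partial_jf(x)=1$ \emph{exceptional} if $\Pi'\Pi''<e^{(1-12\eps)s}$. Let $X_B$ be the sum over $j\in B$ of the conditional probability that $(j,x)$ is exceptional. Each edge belongs to $U_\rho$ with probability $\rho$, and $\rho I\le Cs$. So Lemma~\ref{likely} gives
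\begin{align}\label{except}
\E\sum_BX_B\le Cs\big(e^{-c_\eps s}+C_\eps s^2\Lambda^{3/2}\theta^{-3}\sqrt\gamma\big).
\end{align}

We need the biased edge-isoperimetric inequality (see \cite{KK}): an increasing set of measure $\sigma$ has total influence at least $\sigma\ln(1/\sigma)/(p\ln(1/p))$. For a decreasing set the same holds with $q$ in place of $p$. Since $q\ln(1/q)\le p\ln(1/p)$, the first form is valid for both kinds of sets.

\begin{lemma}\label{block}
Let $s$ be large in terms of $\eps$. Let $m_-$ and $m_+$ be the conditional means of $f$ just before and just after $B$ is revealed. Put $I_B=\sum_{j\in B}Y_j(\rho)$. Then
\[
\E\big[V_\eps(m_-)-V_\eps(m_+)\mid\F_\rho\big]\le\Big(\frac{p\ln(1/p)}{(1-14\eps)s}+C_\eps e^{-\eps s/2}\Big)I_B+2X_B .
\]
\end{lemma}
\begin{proof}
The estimate is linear, so we may fix the variables of the earlier blocks and average over them at the end. Write the resulting function as $f(y,z)$. Let $I_B(z)$ and $X_B(z)$ be the values of $I_B$ and $X_B$ for fixed $z$. Put $m_z=\E_yf(y,z)$ and $\sigma_z=\min(m_z,1-m_z)$. Call $z$ \emph{small} if $\Pi''(z)\le e^{\eps s}$, and \emph{large} otherwise.

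Let $z$ be small, and put $S=(1-13\eps)s$. Take independent $y,y'$, and change $y$ into $y'$ one coordinate at a time. Every intermediate point has law $\mu_p$. If $f(y,z)\ne f(y',z)$, then some step is pivotal. This step is either exceptional, or it occurs at a point where $\Pi'\ge e^S$.

The maximum of $\Pi'$ along the path is at most the product of the maxima of two independent positive martingales of mean one. By Doob's inequality, the logarithm of each maximum is stochastically dominated by a standard exponential variable. Thus
\[
\sigma_z\le2m_z(1-m_z)\le X_B(z)+(1+S)e^{-S}.
\]
So either $\sigma_z\le2X_B(z)$, or $\sigma_z\le e^{-(1-14\eps)s}$. In the second case we apply the isoperimetric inequality. In both cases,
\begin{align}\label{sigma}
\sigma_z\le\frac{p\ln(1/p)}{(1-14\eps)s}\,I_B(z)+2X_B(z).
\end{align}

Let $\iota_z\in\{0,1\}$ be nearest to $m_z$. Write $m_+=m_0+g_1+g_2$, where $m_0\in[0,1]$ is a constant and
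\[
g_1(y)=\E_z\big[(f-\iota_z)\one_{z\text{ small}}\big],\qquad g_2(y)=\E_z\big[(f-m_z)\one_{z\text{ large}}\big].
\]
Then $\E|g_1|\le\E_z[\sigma_z\one_{z\text{ small}}]$. Markov's inequality gives $|g_2|\le\eta:=e^{-\eps s}$. The Poincar\'e inequality gives $\E|g_1|\le I_B$ and $\E|g_2|\le I_B$.

Put $a=g_1+g_2$. Since $V_\eps$ is concave, $V_\eps(m_-)\le V_\eps(m_0)+V_\eps'(m_0)\E a$. So Lemma~\ref{bellman} yields
\[
V_\eps(m_-)-\E V_\eps(m_+)\le\E\min(|a|,C_\eps a^2).
\]
By considering the cases $|a|\le\sqrt\eta$ and $|a|>\sqrt\eta$, we see that
\[
\min(|a|,C_\eps a^2)\le|g_1|+C_\eps\sqrt\eta\,(|g_1|+|g_2|).
\]
Now use (\ref{sigma}).
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
It remains to show that almost nothing is learned about $f$ before level $\rho$, and that almost everything is known once $\mathcal H$ is revealed. We use the Fourier expansion in the products of the $\chi_e$. For a Boolean function $g$ we have $\sum_S|S|\hat g(S)^2=pq\,I_p(g)$. The standard consequence of hypercontractivity (\cite{KKL,Fr}; see \cite[Chapter 10]{OD} for the biased case) is that, for any set $\mathcal D$ of coordinates and any $d\ge1$,
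\begin{align}\label{kkl}
\sum_{S\cap\mathcal D\ne\emptyset,\ |S|\le d}\hat g(S)^2\le C^d\sum_{j\in\mathcal D}\big(\E|\partial_jg|\big)^{3/2}.
\end{align}

The next lemma already gives the correct order of magnitude, and we claim no novelty for it. To our recollection, restricting to the edges that meet a small set of vertices is also the idea behind \cite{OA}.

\begin{lemma}\label{low}
For some $c>0$ we have $\sum_{0<|S|\le cL}\hat f(S)^2=o(1)$.
\end{lemma}
\begin{proof}
Let $W$ be a random set of $m=\lfloor\sqrt n\rfloor$ vertices, and let $\mathcal E_W$ be the set of edges that meet $W$. Fix all other edges at random. The resulting function $g$ is invariant under permutations of $W$. So each of its influences is at most $I_p(g)/m$.

Choose $d=c_1\ln n$ so that $C^d\le m^{1/8}$. We claim that the Fourier weight of $g$ on the levels $1,\dots,d$ is at most $m^{-1/8}I_p(g)$. This follows from (\ref{kkl}) if $I_p(g)\le\sqrt m$, and it is trivial otherwise. Averaging, we obtain
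\[
\sum_S\hat f(S)^2\,\Prob\big(0<|S\cap\mathcal E_W|\le d\big)\le m^{-1/8}\,\frac{rm}n\,I .
\]
If every vertex covered by $S\neq\emptyset$ has degree greater than $d$, then $|S|>d^{r/(r-1)}/r$. So for small $c$, every $S$ with $0<|S|\le cL$ has a vertex of degree between $1$ and $d$. With probability at least $m/(2n)$, this is the only vertex of $S$ that lies in $W$. Hence the sum in the lemma is at most $2rm^{-1/8}I=o(1)$.
\end{proof}

By Lemma~\ref{low},
\[
\Var(f_\rho)=\sum_{S\ne\emptyset}\hat f(S)^2(1-\rho)^{|S|}\le e^{-cs}+o(1).
\]
Since $V_\eps''$ is bounded, it follows that
\begin{align}\label{start}
V_\eps(\mu_p(f))\le\E V_\eps(f_\rho)+C_\eps e^{-cs}+o(1).
\end{align}

Let $m_*$ be the conditional mean of $f$ given $\F_\rho$ and the variables in $\mathcal H$. We have $V_\eps(m_*)\le2m_*(1-m_*)$. Given $\F_\rho$, the mean of $m_*(1-m_*)$ is the Fourier weight of the restricted function on the sets that are not contained in $\mathcal H$.

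An edge of $U_\rho\setminus\mathcal H$ either has $Y_j(\rho)\ge y_0$ and is not regular, or has $Y_j(\rho)<y_0$. The edges of the first kind have expected total influence at most $\eps$, by Lemma~\ref{regular}. For the edges of the second kind we use (\ref{kkl}), and we bound the weight above level $d$ by the total influence divided by $d$. The expected total influence of the restricted function is $\rho I\le Cs$. Thus
\begin{align}\label{finish}
\E V_\eps(m_*)\le2\eps+Cs\big(d^{-1}+C^d\sqrt{y_0}\big).
\end{align}

We choose the constants in the following order.
\begin{enumerate}
\item Take $s$ large, so that $C_\eps e^{-cs}$, $Cse^{-c_\eps s}$ and $C_\eps se^{-\eps s/2}$ are at most $\eps$, and so that Lemmas~\ref{likely} and~\ref{block} apply.
\item Take $d$, and then $y_0$, so that the right side of (\ref{finish}) is at most $3\eps$.
\item Take $\theta$ as in the construction of the blocks, and $\Lambda$ as in Lemma~\ref{regular}.
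\item Take $\gamma$ so small that the right side of (\ref{except}) is at most $2\eps$.
\item Take $n$ large.
\end{enumerate}
Sum Lemma~\ref{block} over the blocks, and use $\E\sum_BI_B\le sI/L$. Together with (\ref{except}), (\ref{start}) and (\ref{finish}), this gives
\[
V_\eps(\mu_p(f))\le\frac{p\ln(1/p)}{1-14\eps}\cdot\frac IL+C\eps\le\frac{pI}w+C\eps .
\]
This is (\ref{goal}), and the theorem is proved.

\subsection{Proof of Proposition~\ref{sharp} and Corollary~\ref{window}}
Put $\lambda=\ln\frac1{1-\alpha}\le\ln2$. For large $v$, let $n$ be the least integer with $\binom nvp^{\binom vr}\ge\lambda$. Then the number $X$ of $v$-cliques has mean tending to $\lambda$. Taking logarithms, we get $v\sim v_*$ and $\binom vr\sim w$.

The expected number of ordered pairs of cliques with exactly $i$ common vertices is
\[
\Delta_i=(\E X)\binom vi\binom{n-v}{v-i}p^{\binom vr-\binom ir}.
\]
We use $\binom ir\le(i/v)^2\binom vr$ and $n^{-v}\le p^{\binom vr}\le(Cv/n)^v$. These give
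\[
\Delta_i\le C(2v^2n^{-1/2})^i\quad\text{for}\quad i\le v/2,\qquad
\Delta_{v-j}\le C(Cv^{5/2}n^{-1/2})^j\quad\text{for}\quad 1\le j<v/2 .
\]
Hence $\sum_{r\le i<v}\Delta_i\to0$. Also, two random $v$-sets are disjoint with probability tending to $1$. By the Chen--Stein theorem \cite{AGG}, $X$ converges in law to a Poisson variable of mean $\lambda$. In particular $\mu_p(f)\to\alpha$.

The quantity $pI_p(f)$ is the expected number of edges that are present and pivotal. Such an edge belongs to every $v$-clique, and the probability that two cliques share an edge tends to $0$. Therefore
\[
pI_p(f)=\binom vr\big(\Prob(X=1)+o(1)\big)=\big(\lambda e^{-\lambda}+o(1)\big)w=(V(\alpha)+o(1))w .
\]
This proves the proposition.

For the corollary, combine (\ref{russo}) with Theorem~\ref{main}, and with its dual form if the densities exceed $1/2$. First we get $p_{\alpha'}-p_\alpha=O(1/w)$, so every density in the window tends to $p$. Then we integrate the inequality $d\mu_p/dp\ge(V(\mu_p)-o(1))w/p$.

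For the cliques above, the same Poisson limit holds at density $p\exp(\tau/\binom vr)$, with mean $\lambda e^\tau$. So the window has width
\[
(1+o(1))\,\frac pw\,\ln\frac{\ln(1-\alpha')}{\ln(1-\alpha)},
\]
which equals the bound in the corollary when $\alpha'\le1/2$.

\section{Concluding remarks}
The function $V$ was found from a control problem. Consider a martingale that starts at $m$, ends at $0$ or $1$, and moves by rare jumps together with their compensating drift. If each jump is charged its size, the least expected cost should satisfy the linear part of (\ref{local}). We ask for equality in one direction (compare \cite{IV}), namely for the jump to $1$. This gives
\[
V+(1-m)V'=1-m,\qquad V(0)=0,
\]
whose solution is $(1-m)\ln\frac1{1-m}$. The proof above does not use this heuristic. The same profile appears in Wu's logarithmic Sobolev inequality on Poisson space \cite{Wu}.

The factor $w$ also comes from a differential equation. For graphs, Lemma~\ref{pin} says roughly that $D\le\ell^2/(uL)$, while $\ell$ decreases at rate $D$. The barrier in Lemma~\ref{tuples} is a slightly perturbed solution of the corresponding Riccati equation.

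Several other ingredients have precedents. Bellman functions for isoperimetric inequalities on the cube go back to Bobkov \cite{Bob}. Martingale proofs of influence inequalities appear in \cite{FS,EG}, and Falik and Samorodnitsky \cite{FS} studied the constants in such inequalities. Inequality (\ref{hyper}) is a form of hypercontractivity for the erasure channel, which was studied by Nair and Wang \cite{NW}. The choice of a level at which $\nu_j$ is close to a product measure is a variant of the pinning argument; see \cite{El}.

Finally, we note what is not proved here. The density must stay bounded away from $0$ and $1$, and we give no rate for the error term. Sharpness is shown along a sequence of $n$. When $p<1/2$ and $\mu_p(f)>1/2$, the bound (\ref{our}) holds, but we do not claim that it is optimal.

\end{document}
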